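\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{examples}[theorem]{Examples}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\nil}{\mathrm{nil}\text{-}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\bT}{\mathbb T}
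\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\Gm}{\mathbb G_m}

\begin{document}
\title{Koszul--Langlands duality for toroidal group imbeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The formality conjecture of Soergel and Lunts is one half of a larger picture. In the other half, the $Ext$ algebra of the equivariant intersection cohomology complexes describes an abelian category attached to the Langlands dual group. {\it We construct the dual side, and prove the duality in both directions, for every toroidal imbedding $X$ of a complex connected reductive group $G$.} The dual variety is $X^\vee=G^\vee\times Y$, where $Y$ is a union of cones of highest weight vectors read off from the fan of $X$. Perverse sheaves with unipotent monodromy on either variety are equivalent to nilpotent modules over the equivariant $Ext$ algebra of the other. No smoothness or completeness is assumed. {\it In particular, the wonderful compactification is dual to the product of $G^\vee$ with its basic affine space.}

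We also show that the two $Ext$ algebras become Koszul dual Koszul algebras after a stabilization, and we deduce a character duality of Kazhdan--Lusztig type.
\end{abstract}
\maketitle

\centerline{\bf Table of contents}
\vskip .2cm
1. Introduction and statement of results.

2. Toroidal Group Imbeddings and their Duals: Steps 1 and 2.

3. Proof of Theorem \ref{main}(i): Step 3.

4. Proof of Theorems \ref{main}(ii) and \ref{koszul}: Step 4.

5. Conclusions: Proof of Corollary \ref{cor}.

\section{\bf Introduction}

Soergel's program \cite{So01} makes two predictions about the algebra of equivariant extensions between intersection cohomology complexes. The first, the Soergel--Lunts conjecture, is that this algebra determines the equivariant derived category. The second is that its nilpotent modules form a category of independent interest on the Langlands dual side.

The first prediction was verified for toric varieties in \cite{Lu95}, for complete symmetric varieties in \cite{Gu05}, for flag varieties in \cite{Sc11}, and in further cases in \cite{SVW}. Joshua \cite{Jo20} treated projective toroidal imbeddings of a reductive group $G$, with the action of $G\times G$. For this last class the second prediction has been known at the two extremes. For $X=G$ it is the duality of Soergel, Beilinson--Ginzburg--Soergel and Bezrukavnikov--Yun \cite{So90,BGS,BY}. For affine toric varieties it is due to Braden and Lunts \cite{BL06}.

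{\it The goal of this paper is to establish the duality for all toroidal group imbeddings.} We know of no earlier candidate for the dual variety, even for the wonderful compactification. The closest work is the following.

\vskip .1cm\noindent
$\bullet$ Springer \cite{Sp02} computed the intersection cohomology of the Borel orbit closures in the wonderful compactification. Chen and Dyer \cite{CD} identified his polynomials with inverse Kazhdan--Lusztig polynomials of an auxiliary Coxeter group, which in general is neither finite nor affine.

\vskip .1cm\noindent
$\bullet$ For {\it smooth affine} spherical varieties, Finkelberg, Ginzburg and Travkin conjectured a Koszul duality of this kind. Braverman, Finkelberg and Travkin \cite{BFT} deduce a $\mathbb Z/2$-graded form of it from the local conjecture of \cite{BZSV}. Toroidal imbeddings are seldom affine and often singular, so they lie outside that framework. Singular cones do occur as dual spaces in the numerical examples of \cite{CV}.

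\vskip .2cm
Let $B=TU$ and $B^-=TU^-$ be opposite Borel subgroups of $G$. Let $W$ be the Weyl group and $N=X_*(T)$. Let $T^\vee\subset B^\vee\subset G^\vee$ be the dual data, so that $N=X^*(T^\vee)$. A toroidal imbedding $X$ of $G$ corresponds to a fan $\Sigma$ supported in the dominant chamber of $N_{\mathbb R}$. The lattice points of $\Sigma$ are therefore highest weights for $G^\vee$.

Choose a finite set $\Gamma$ of nonzero lattice points of $\Sigma$ that contains generators of every semigroup $\sigma\cap N$. Let $v_\lambda$ be a highest weight vector in the irreducible $G^\vee$-module $V_\lambda$, and put
\[
y_\sigma=\sum_{\lambda\in\Gamma\cap\sigma}v_\lambda\in\bigoplus_{\lambda\in\Gamma}V_\lambda,\qquad
Y=\bigcup_{\sigma\in\Sigma}G^\vee y_\sigma,\qquad X^\vee=G^\vee\times Y.
\]
The components of $Y$ are horospherical varieties of the type studied in \cite{VP}. The group $G^\vee$ acts on both sides of $X^\vee$, by $g(u,y)h=(guh,gy)$.

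Let $W_\sigma$ be the pointwise stabilizer of $\sigma$. The $B\times B^-$-orbits on $X$ are indexed by
\[
I=\{(\sigma,a)\mid \sigma\in\Sigma,\ a\in W\times_{W_\sigma}W\}.
\]
There are usually infinitely many $B^\vee\times B^\vee$-orbits on $X^\vee$, but they group naturally into strata indexed by the same set $I$ (Lemma \ref{strata}).

For $Z=X$ or $X^\vee$, let $D(Z)$ be the category of bounded complexes whose cohomology sheaves are unipotent local systems along the strata. Let $\cP(Z)$ be its perverse heart, with simple objects $\IC_i$, $i\in I$. Write $\bT$ for $T\times T$, respectively $T^\vee\times T^\vee$, and put
\[
E(Z)=\Ext^\bullet_{\bT}\Big(\bigoplus_i\IC_i,\bigoplus_i\IC_i\Big).
\]
This is also the $Ext$ algebra for the product of the two Borel subgroups. For a graded algebra $E$, let $\nil E$ be the category of finite dimensional modules killed by all elements of large degree.

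\begin{theorem}\label{main}
Let $X$ be any toroidal imbedding of a complex connected reductive group. Then there are equivalences of abelian categories
\[
\mathrm{(i)}\ \ \cP(X)\simeq\nil E(X^\vee),\qquad\qquad \mathrm{(ii)}\ \ \cP(X^\vee)\simeq\nil E(X).
\]
Each sends $\IC_i$ to the simple module labelled by $i$. Moreover $D(Z)\simeq D^b(\cP(Z))$ for $Z=X,X^\vee$.
\end{theorem}

The algebras $E(Z)$ need not be generated in degree one. To repair this, let $n=\dim\bT$, and let $\bT$ act on $\bA^n$ through an isomorphism $\bT\cong\Gm^n$. Let $\tilde E(Z)$ be the $\bT$-equivariant $Ext$ algebra of the sheaves $\IC_i\boxtimes\IC(\bA^J)$ on $Z\times\bA^n$, where $\bA^J$ runs over the coordinate subspaces. The algebra $E(Z)$ is the corner of $\tilde E(Z)$ given by $J=\emptyset$.

\begin{theorem}\label{koszul}
For matching choices of the isomorphisms $\bT\cong\Gm^n$, the algebras $\tilde E(X)$ and $\tilde E(X^\vee)$ are Koszul, and each is the Yoneda algebra of the other.
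\end{theorem}

\begin{corollary}\label{cor}
\begin{enumerate}[\rm(i)]
\item Let $\Delta_i\in\cP(X)$ be the extension by zero of the constant perverse sheaf on the $i$-th orbit. Then $[\Delta_i:\IC_j]$ is the total dimension of the stalk, along the $i$-th stratum of $X^\vee$, of the $j$-th intersection cohomology complex of $X^\vee$.
\item The category $D^b_{B\times B^-}(X)$ is equivalent to the triangulated category of dg-modules over $(E(X),d=0)$ generated by the indecomposable summands of $E(X)$.
\item Let $\mathcal B$ be the $G\times G$-equivariant $Ext$ algebra of $X$ considered in \cite{Jo20}, and let $\mathcal B'=\mathcal B\otimes_{H^\bullet_{G\times G}(pt)}H^\bullet_{T\times T}(pt)$. Then $\nil\mathcal B'$ is the Serre quotient of $\cP(X^\vee)$ by the objects $\IC_{\sigma,a}$ with $a\neq1$.
\end{enumerate}
\end{corollary}

The proof has four steps.

\subsection{\it Step 1} We match the strata of $X$ and $X^\vee$. We then let the category of Soergel bimodules act on both sides of each variety. It acts by free-monodromic tilting sheaves on $X$, and by semisimple complexes on $X^\vee$.

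\subsection{\it Step 2} The strata with $a=1$ form an {\it open} subset of $X$ and a {\it closed} subset of $X^\vee$. Both are toric up to inessential factors. We prove the duality for these subsets by adapting \cite{BL06}.

\subsection{\it Step 3} This is the main step. Soergel bimodules applied to the toric objects produce all projective objects on $X$ and all simple objects on $X^\vee$. We show that on each side the morphisms are generated by three kinds of maps: maps of bimodules, toric maps, and isomorphisms that move a reflection of $W_\sigma$ across the toric object attached to $\sigma$. We do not need to find the relations, because both categories imbed in the same localized category. This proves Theorem \ref{main}(i).

\subsection{\it Step 4} After multiplication by $\bA^n$, equivariant extensions can be computed in the abelian category of equivariant perverse sheaves. A weight argument on $X^\vee$, combined with Step 3 for the group $G\times\Gm^n$, then gives Theorem \ref{koszul} and Theorem \ref{main}(ii).

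\begin{remarks}
1. If $X$ is smooth, the proof shows that $E(X^\vee)$ is Morita equivalent to the $Ext$ algebra of the direct image of a constant sheaf under a proper map from a smooth variety. It is thus a convolution algebra in equivariant Borel--Moore homology.

2. We treat neither imbeddings with colors nor non-unipotent monodromy, and we make no claim about the Soergel--Lunts conjecture for arbitrary actions.
\end{remarks}

\noindent{\bf Conventions}. Varieties are complex and may be reducible. Sheaves have coefficients in $k=\bar{\mathbb Q}_\ell$, and live in the classical topology except in Lemma \ref{weights}. Functors on sheaves are derived. We put $S=\Sym(N\otimes k)$, write $\hat S$ for its completion at the origin, and put $R=\hat S^W$. The ring $S$ acts by logarithms of monodromy on the side of $G$, and as $H^\bullet_{T^\vee}(pt)$ on the side of $G^\vee$. Verdier duality identifies each of our $Ext$ algebras with its opposite, so we do not distinguish left from right modules. The letter $s$ always denotes a simple reflection, and $G_s$ is the corresponding minimal parabolic subgroup of $G$ or of $G^\vee$.

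\section{\bf Toroidal Group Imbeddings and their Duals}

\subsection{\bf Good stratifications}
Let a torus $\bT$ act on a variety $Z$, partitioned into finitely many stable locally closed subvarieties $j_i:Z_i\to Z$. We call these strata, without imposing the frontier condition. Put $\Delta_i=j_{i!}k[\dim Z_i]$ and $\nabla_i=j_{i*}k[\dim Z_i]$.

\begin{definition}
The partition is {\it good} if the following hold.
\begin{enumerate}[\rm(a)]
\item The strata can be ordered so that the unions $Z_{\le i}$ are closed.
\item Each $Z_i$ is smooth and affine. It contains a $\bT$-orbit with connected stabilizer whose inclusion is a homotopy equivalence.
\item The $\Delta_i$ and the $\nabla_i$ generate the same triangulated subcategory $D_\bT(Z)$ of the equivariant derived category.
\end{enumerate}
\end{definition}

We then define $D(Z)$, $\cP(Z)$ and $E(Z)$ as in the introduction. By (c), $D(Z)$ is glued from the categories $D(Z_i)$. By (b), the functors $j_{i!}$ and $j_{i*}$ are $t$-exact, and $S_i=H^\bullet_\bT(Z_i)$ is a polynomial ring.

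For $F\in D_\bT(Z)$ put $F_i=H^\bullet_\bT(Z_i,j_i^*F)$ and $F_i^!=H^\bullet_\bT(Z_i,j_i^!F)$. We call $F$ {\it $*$-even} if no $j_i^*F$ has odd cohomology sheaves. In that case $j_i^*F$ is a sum of shifted constant sheaves, and $F_i$ is free over $S_i$. We define {\it $!$-even} similarly, and {\it even} means both.

\begin{lemma}\label{parity}
Let $F$ be $*$-even and $F'$ be $!$-even. Let $\Ext_{\le i}\subset\Ext^\bullet_\bT(F,F')$ consist of the classes that vanish off $Z_{\le i}$. Then $\Ext^\bullet_\bT(F,F')$ lies in even degrees, it surjects onto the corresponding group for any open union of strata, and
\[
\Ext_{\le i}/\Ext_{<i}=\Hom_{S_i}(F_i,F_i'^{\,!}).
\]
If a shift of $\IC_i$ is even, then the maps $\Ext^\bullet_\bT(F,\IC_i)\to\Hom_{S_i}(F_i,S_i)$ and $\Ext^\bullet_\bT(\IC_i,F')\to F_i'^{\,!}$ are onto.
\end{lemma}

\begin{proof}
The groups $\Ext^\bullet_\bT(j_i^*F,j_i^!F')=\Hom_{S_i}(F_i,F_i'^{\,!})$ lie in even degrees. So all the long exact sequences of open and closed decompositions break into short ones. The last assertion is a special case, since $\IC_i$ is supported on $Z_{\le i}$.
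\end{proof}

\subsection{\bf Basic definitions and examples}
For $\sigma\in\Sigma$ let $N_\sigma=N\cap\mathbb R\sigma$. Let $T_\sigma\subset T$ be the subtorus with cocharacter lattice $N_\sigma$, and let $T^\vee_\sigma$ be the quotient of $T^\vee$ with character lattice $N_\sigma$. Let $Q_\sigma\supset B$ and $Q_\sigma^-\supset B^-$ be the parabolic subgroups whose common Levi subgroup $L_\sigma$ has Weyl group $W_\sigma$. Define $Q_\sigma^\vee$ and $L_\sigma^\vee$ likewise.

We use the following facts from \cite[\S6.2]{BK05} and \cite[\S29]{Ti11}, with signs chosen to make $\Sigma$ dominant.
\begin{itemize}
\item The toric variety $\bar T_+$ of $\Sigma$ lies in $X$, and $X_+=U\bar T_+U^-\cong U\times\bar T_+\times U^-$ is open in $X$.
\item $X_+$ is the preimage of the big cell of the wonderful compactification of $G_{ad}$. Hence the inclusion $X_+\to X$ is affine.
\item The $G\times G$-orbits are $O_\sigma=Gx_\sigma G$, where $x_\sigma\in\bar T_+$ is the distinguished point of $\sigma$. The stabilizer of $x_\sigma$ is
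\[
H_\sigma=(R_uQ_\sigma^-\times R_uQ_\sigma)\,\mathrm{diag}(L_\sigma)\,(T_\sigma\times1).
\]
\end{itemize}
We write $\bar T_\sigma\subset\bar T_+$ for the affine $T_\sigma$-toric variety of the cone $\sigma$.

On the dual side,
\[
Y_\sigma=\overline{T^\vee y_\sigma}=\bigcup_{\tau\le\sigma}T^\vee y_\tau\cong\Spec\bC[\sigma\cap N],
\]
and $Q^\vee_\sigma$ acts on $Y_\sigma$ through $T_\sigma^\vee$. The union $Y_+=\bigcup_\sigma Y_\sigma$ is closed and $B^\vee$-stable, so $Y=G^\vee Y_+$ is closed. Put $X_+^\vee=B^\vee\times Y_+$. The $G^\vee\times G^\vee$-orbits on $X^\vee$ are $O^\vee_\sigma=G^\vee\times G^\vee y_\sigma$, with base points $x^\vee_\sigma=(1,y_\sigma)$.

\begin{examples}
\begin{enumerate}[\rm(i)]
\item If $X=G$, then $X^\vee=G^\vee$.
\item If $X$ is an affine toric variety with a fixed point, then $Y$ is the toric variety of the dual cone.
\item If $X$ is the wonderful compactification of an adjoint group, then $Y=\Spec\bC[G^\vee/U^\vee]$. For $G=PGL_2$, the variety $\mathbb P^3$ is dual to $SL_2\times\bA^2$, and each has six strata.
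\end{enumerate}
\end{examples}

\subsection{\bf Step 1 of the proof of Theorem \ref{main}}
The set $W\times_{W_\sigma}W$ consists of pairs $(x,y)$ modulo the relation $(xw,y)\sim(x,wy)$, $w\in W_\sigma$. It has left and right actions of $W$ and a base point $1$. Let $|a|$ be the minimum of $l(x)+l(y)$ over the class $a$. The parity of $l(x)+l(y)$ is constant on a class, so $|sa|=|a|\pm1$ and $|as|=|a|\pm1$. {\it We fix a total order on $I$ refining the lexicographic order on the pairs $(\dim\sigma,|a|)$.}

\begin{lemma}\label{strata}
There are partitions $O_\sigma=\bigsqcup_aX_{\sigma,a}$ and $O^\vee_\sigma=\bigsqcup_aX^\vee_{\sigma,a}$ into smooth subvarieties, stable under the Borel subgroups, with the following properties.
\begin{enumerate}[\rm(i)]
\item The $X_{\sigma,a}$ are the $B\times B^-$-orbits. We have $X_{\sigma,1}=X_+\cap O_\sigma$ and $X^\vee_{\sigma,1}=X^\vee_+\cap O^\vee_\sigma$, and
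\[
\dim X_{\sigma,1}-\dim X_{\sigma,a}=|a|=\dim X^\vee_{\sigma,a}-\dim X^\vee_{\sigma,1}.
\]
\item In either variety, let $Z'$ be the smaller and $Z''$ the larger of the strata labelled $(\sigma,a)$ and $(\sigma,sa)$. Then $Z'\cup Z''$ is $G_s$-stable, and the action map $BsB\times_BZ'\to Z''$ is an isomorphism (with $B^\vee$ in place of $B$ for $X^\vee$). The same holds on the right.
\end{enumerate}
\end{lemma}

\begin{proof}
For $X$, compare \cite{Bri98,Sp02}. Under $g_1^{-1}x_\sigma g_2\leftrightarrow(g_1B,g_2B^-)$, the Borel orbits on $O_\sigma$ correspond to the $H_\sigma$-orbits on $G/B\times G/B^-$. In the same way, the Borel-stable subsets of $O^\vee_\sigma$ correspond to the subsets of $(G^\vee/B^\vee)^2$ that are stable under the stabilizer of $x_\sigma^\vee$. This stabilizer is contained in
\[
H^\vee_\sigma=(R_uQ^\vee_\sigma\times R_uQ^\vee_\sigma)\,\mathrm{diag}(L^\vee_\sigma).
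\]
{\it We define the strata of $O_\sigma^\vee$ to be the subsets corresponding to the $H_\sigma^\vee$-orbits.}

In both cases, decompose each flag variety into orbits of the parabolic subgroup. Each such orbit is an affine bundle over the flag variety of the Levi subgroup, and its fibers are the orbits of the unipotent radical. Now apply the Bruhat decomposition of the Levi subgroup. One finds that every orbit passes through a torus fixed point $(x^{-1},y)$, and that two such points lie in the same orbit exactly when the pairs $(x,y)$ have the same class $a$.

Represent $a$ by $(xw,y)$, with $w\in W_\sigma$, $x$ minimal in $xW_\sigma$ and $y$ minimal in $W_\sigma y$. Then $|a|=l(x)+l(w)+l(y)$. The $H_\sigma$-orbit has codimension $|a|$, and the $H^\vee_\sigma$-orbit has dimension $|a|+\dim Q^\vee_\sigma/B^\vee$. For $a=1$ the latter is the diagonal of $(Q_\sigma^\vee/B^\vee)^2$, which corresponds to $B^\vee\times T^\vee y_\sigma$. This proves (i).

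For (ii), consider the projective line of type $s$, in the first factor, through $(x^{-1},y)$. The diagonal torus has three orbits on it. Its two fixed points have classes $a$ and $sa$, so they lie in orbits of different dimensions. The stabilizer of the line in $H_\sigma$, or in $H_\sigma^\vee$, therefore has exactly two orbits on it: a point and an affine line. Hence $Z'\cup Z''$ is $G_s$-stable, and the action map is a bijection of smooth varieties.
\end{proof}

The initial segments of $I$ thus give {\it open} subsets of $X$ and {\it closed} subsets of $X^\vee$.

Let $\cH$ be the monoidal category of completed Soergel bimodules. It is generated under tensor products, sums and summands by the bimodules $\Theta_s=\hat S\otimes_{\hat S^s}\hat S$. Its objects are $R$-central and have duals $A^*$, with $\Theta_s^*=\Theta_s$. For a set $J$ of simple reflections, let $\cH_J$ be the subcategory generated by the unit and the $\Theta_s$, $s\in J$. We use two known monoidal realizations of $\cH$.

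\vskip .1cm
(E) $\cH$ is the category of semisimple complexes in $D^b_{B^\vee\times B^\vee}(G^\vee)$, with morphisms $\Ext^\bullet\otimes_{S^W}R$. See \cite{So01} and \cite[\S3]{BY}.

(M) $\cH$ is the category of free-monodromic tilting sheaves in the completed unipotently monodromic derived category of $U\backslash G/U$. These sheaves have no extensions in nonzero degrees, and they generate the completed category. See \cite[\S4]{BY}, and \cite[\S11]{BR} for the classical topology.
\vskip .1cm

In both ambient categories, the standard objects $\Delta_w$ and the costandard objects $\nabla_w$ multiply along reduced expressions, and $\Delta_s^{-1}=\nabla_s$. The object $\Theta_s$ is an extension of the unit and $\Delta_s$, and also of the unit and $\nabla_s$. These extensions involve shifts in (E), but not in (M).

Realization (E) acts on both sides of the equivariant derived category of $X^\vee$ by convolution. Realization (M) acts on $D(X)$ on the left. The convolution of \cite[\S4.3]{BY} and \cite[\S7]{BR} is defined by the same formula for any $G$-variety. On $B$-equivariant complexes, which generate $D(X)$, it is ordinary convolution over $B$.

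For the right action on $X$, let $K$ be the extension by zero of the free pro-unipotent perverse local system on $BB^-\subset G$. It is a translate of $\Delta_{w_0}$, hence an invertible kernel. We let $A\in\cH$ act on the right through $K^{-1}*A*K$. By the braid relations, this conjugation takes $\Delta_w$ and $\nabla_w$ to the objects of the same name for $B^-$.

Let $\Delta',\nabla'$ and $\Delta'',\nabla''$ be the objects attached to the strata $Z'$ and $Z''$ of Lemma \ref{strata}(ii). That lemma gives
\begin{equation}\label{conv}
\Delta_s*\Delta'=\Delta'',\qquad\nabla_s*\nabla'=\nabla''.
\end{equation}
Using $\Delta_s^{-1}=\nabla_s$, we deduce that
\begin{equation}\label{wall}
\begin{aligned}
&\Theta_s*\Delta_{\sigma,a}\text{ is an extension of }\Delta_{\sigma,a}\text{ and }\Delta_{\sigma,sa},\\
&\Theta_s*\nabla_{\sigma,a}\text{ is an extension of }\nabla_{\sigma,a}\text{ and }\nabla_{\sigma,sa}.
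\end{aligned}
\end{equation}
Shifts occur here on $X^\vee$, but not on $X$. The same statements hold on the right.

For each $i=(\sigma,a)$, choose a representative $(x,y)$ of $a$ with $l(x)+l(y)=|a|$. Let $A_i$ and $A_i'$ be the products of the $\Theta_s$ along reduced expressions of $x$ and $y$.

\begin{proposition}\label{good}
\begin{enumerate}[\rm(i)]
\item The stratifications of $X$ and $X^\vee$ are good.
\item $\cH$ acts on both sides of $\cP(X)$ by exact functors.
\item On $X^\vee$, for $i=(\sigma,a)$, the complex $A_i*\IC_{\sigma,1}*A_i'$ is the sum of one shifted copy of $\IC_i$ and of shifted $\IC_h$ with $h<i$. Every $\IC_i$ on $X^\vee$ is even up to a shift.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) The strata of $X$ are orbits of a solvable group, and $X^\vee_{\sigma,a}\cong\bA^{|a|}\times X^\vee_{\sigma,1}$. So all strata are affine. Translation by a lift of $s$ is a homotopy equivalence $Z'\to Z''$ and normalizes $\bT$. By induction on $|a|$, condition (b) therefore holds for the $\bT$-orbits through $\dot xx_\sigma\dot y$ and $\dot xx^\vee_\sigma\dot y$.

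Condition (c) is clear for $X$ and for $X^\vee_+$, where the strata are orbits with connected stabilizers. By \eqref{wall}, the $\Delta_i$ on $X^\vee$ generate the smallest triangulated category that contains the $\Delta_{\sigma,1}$ and is stable under all $\Theta_s$ on both sides. The same is true of the $\nabla_i$. So (c) holds for $X^\vee$.

(ii) This follows from \eqref{wall}. Indeed, the two halves of the perverse $t$-structure are generated under extensions by the $\Delta_i[m]$ and by the $\nabla_i[-m]$, $m\ge0$.

(iii) The first assertion follows from \eqref{wall} and the decomposition theorem. A stalk of $\IC(Y_\sigma)$ is the intersection cohomology of an affine toric variety with a fixed point. It is thus a summand of the cohomology of a projective toric resolution, which is generated by classes of invariant divisors. So $\IC_{\sigma,1}$ is $*$-even up to a shift.

A stalk of $k_{G_s}*F$ on $Z'\cup Z''$ is the cohomology of $F$ on a projective line, which is the union of a point of $Z'$ and an affine line in $Z''$. Hence this convolution preserves $*$-evenness. So every $\IC_i$ is $*$-even up to a shift, and $!$-evenness follows by duality.
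\end{proof}

\begin{lemma}\label{restr}
For $A\in\cH$ and a set $J$ of simple reflections, there is a morphism $r_JA\to A$, with $r_JA\in\cH_J$, that has the following properties.
\begin{enumerate}[\rm(i)]
\item In {\rm(E)}, its cone lies in the triangulated category generated by the $\nabla_w$ with $w\notin W_J$.
\item In {\rm(M)}, the cone of its transpose $A^*\to(r_JA)^*$ lies in the triangulated category generated by the $\Delta_w$ with $w\notin W_J$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\iota$ be the inclusion of the parabolic subgroup $Q^\vee_J$ in $G^\vee$, and put $r_JA=\iota_*\iota^!A$. Then (i) is clear. For a suitable central cocharacter of the Levi subgroup, $Q_J^\vee/B^\vee$ is a fixed component of $G^\vee/B^\vee$ that equals its own attracting set. So $\iota^!$ is a hyperbolic localization, and it preserves purity by Braden's theorem \cite{Br03}. Hence $r_JA\in\cH_J$.

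The map $\Hom(A',r_JA)\to\Hom(A',A)$ is bijective for all $A'\in\cH_J$. This is a statement about $\cH$, so we may transpose it and read it in (M). There it says that the cone in (ii) has no maps of any degree to $\cH_J$. The objects of $\cH_J$ generate the sheaves supported on the parabolic subgroup. So the cone restricts to zero on that subgroup, which is (ii).
\end{proof}

\subsection{\bf Step 2 of the proof of Theorem \ref{main}}
In this subsection $\Sigma$ may be any fan in $N_{\mathbb R}$. Then $\bar T_+$ is its toric variety, and $Y_+$ is a union of closed toric subvarieties $Y_\sigma\cong\Spec\bC[\sigma\cap N]$ with $Y_\sigma\cap Y_\tau=Y_{\sigma\cap\tau}$. For a single cone, the proposition below is essentially in \cite{BL06}, and the functor $\kappa$ in its proof follows that paper. We give the proof because we need arbitrary fans, and also property (iii).

For each $\sigma$, fix a basis $\beta_1,\dots,\beta_m$ of the free $\Sym(N_\sigma\otimes k)$-module $\Ext^\bullet_{T_\sigma^\vee}(\IC(Y_0),\IC(Y_\sigma))$. Here $Y_0$ is the origin. It is also an $S$-basis of the corresponding $T^\vee$-equivariant group.

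\begin{proposition}\label{toric}
\begin{enumerate}[\rm(i)]
\item The algebra $E(Y_+)$ is torsion free over $S$. The map $(\beta_j):\IC(Y_0)^m\to\IC(Y_\sigma)$ becomes invertible over the fraction field of $S$.
\item There is an $S$-linear equivalence $\Phi=\bigoplus_\sigma\Phi_\sigma:\cP(\bar T_+)\to\nil E(Y_+)$, which respects the labels of the simple objects.
\item The functors $\Phi_\sigma$ and $\Phi_0$, and the transformations $\Phi_\sigma\to\Phi_0$ induced by the $\beta_j$, factor through the restriction $F\mapsto F|_{\bar T_\sigma}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $S_\tau=S/N_\tau S$. A {\it sheaf} on $\Sigma$ is a family of $S_\tau$-modules $M_\tau$ with compatible $S$-linear maps $M_\tau\to M_\sigma$ for $\tau\le\sigma$. In a {\it cosheaf} the maps go the other way. For an $S_\nu$-module $V$ we use three objects:
\begin{itemize}
\item the sheaf $\delta_\nu V$, equal to $V$ at $\nu$ and to zero elsewhere;
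\item the sheaf $c_\nu V$, equal to $V$ on the faces of $\nu$ and to zero elsewhere;
\item the cosheaf $q_\nu V$, equal to $V$ on the faces of $\nu$ and to zero elsewhere.
\end{itemize}
The functor $c_\nu$ is right adjoint to evaluation at $\nu$, and $q_\nu$ is left adjoint to it.

(i) Consider $O\mapsto H^\bullet_{T^\vee}(O,\IC(Y_\sigma))$ on the stable open subsets of $Y_+$. By Lemma \ref{parity} and the Mayer--Vietoris sequence, this is a flabby sheaf $\cL_\sigma$ on $\Sigma$; it is the minimal extension sheaf of \cite{BBFK}. The star of an orbit in $Y_\sigma$ contracts onto that orbit. So $\cL_{\sigma,\nu}$ is the free $S_\nu$-module $\IC(Y_\sigma)_\nu$. Put $\cL^!_{\sigma,\nu}=\IC(Y_\sigma)^!_\nu$, which is also free. The sheaf $\cL_\sigma$ has a filtration with quotients $\delta_\nu\cL_{\sigma,\nu}$. Being flabby, it also has one with quotients $c_\nu\cL^!_{\sigma,\nu}$.

By adjunction, $\RHom(\delta_\nu V,c_\mu V')$ vanishes for $\nu\neq\mu$, and equals $\RHom_{S_\nu}(V,V')$ for $\nu=\mu$. Hence the $\cL_\sigma$ have no higher extensions among them, and $\Hom(\cL_\sigma,\cL_\tau)$ is filtered with quotients $\Hom_{S_\nu}(\cL_{\sigma,\nu},\cL^!_{\tau,\nu})$. Comparing with Lemma \ref{parity}, we get
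\[
E(Y_+)=\End(\cL),\qquad\cL=\bigoplus_\sigma\cL_\sigma.
\]
The module $\cL_{\sigma,0}$ is free over $S$, and it surjects onto every $\cL_{\sigma,\nu}$. So $\End(\cL)$ is torsion free. The stalks at $\nu\neq0$ are torsion, which gives the second assertion.

(ii) To a sheaf $M$ attach the complex of cosheaves $\kappa M$ with
\[
(\kappa M)^p=\bigoplus_{\dim\tau=p}q_\tau M_\tau.
\]
Its differential is formed from the structure maps of $M$ and the incidence signs of $\Sigma$. Then $\kappa\delta_\nu V=q_\nu V[-\dim\nu]$. The complex $(\kappa c_\mu V)_\nu$ is the cellular complex of the interval $[\nu,\mu]$, tensored with $V$. It is acyclic for $\nu\neq\mu$, and equals $V[-\dim\mu]$ for $\nu=\mu$. So $\kappa$ preserves $\RHom(\delta_\nu V,c_\mu V')$. It follows that
\[
\RHom(\kappa\cL,\kappa\cL)=E(Y_+),\qquad(\kappa\cL_\sigma)_\nu\simeq\cL^!_{\sigma,\nu}[-\dim\nu].
\]
By induction on $\dim\sigma$, the $\kappa\cL_\sigma$ generate the same triangulated category as the projective generators $q_\nu S_\nu$. Let $r$ be the rank of $N$, and put $\Phi_\sigma=\RHom(\kappa\cL_\sigma[r],-)$. Then $\Phi$ is an $S$-linear equivalence from the derived category of cosheaves to that of $E(Y_+)$-modules. It matches the complexes whose total cohomology is finite dimensional and $S$-nilpotent.

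Such complexes of cosheaves form the category $D(\bar T_+)$. Indeed, by \cite[\S4]{BL06}, complexes whose cohomology is locally constant on the orbits form the derived category of cosheaves of modules over the group algebras $k[N/N_\tau]$. The correspondence takes stalks at the points $x_\tau$. In the unipotent case one takes logarithms. By the Artin--Rees lemma, the extension groups between nilpotent objects are the same in both settings, and may be computed among nilpotent objects.

It remains to show that $\Phi$ is $t$-exact. The complex $\Phi_\sigma(F)$ is filtered by the complexes $\Hom_{S_\tau}(\cL_{\sigma,\tau},F_\tau)[\dim\tau-r]$, so $\Phi$ is right $t$-exact. The derived right adjoint of evaluation at $\nu$ preserves finite dimensional nilpotent cohomology. It is therefore the direct image from the corresponding orbit, and
\[
\Phi_\sigma(\nabla_\nu)=\RHom_{S_\nu}(\cL^!_{\sigma,\nu},k).
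\]
This lies in degree $0$, so $\Phi$ is left $t$-exact. It vanishes unless $\nu\le\sigma$ and equals $k$ for $\nu=\sigma$, which identifies the labels.

(iii) The sheaves $\cL_\sigma$ and $\cL_0$ are supported on the faces of $\sigma$. They are obtained by extension of scalars from $\Sym(N_\sigma\otimes k)$, and so are the maps $\beta_j$. On cosheaves, restriction to $\bar T_\sigma$ means restricting to the faces of $\sigma$ and restricting scalars to $\Sym(N_\sigma\otimes k)$. The claim follows from the formula for $\Phi_\sigma$.
\end{proof}

\section{\bf Proof of Theorem \ref{main}(i): Step 3}

We define two $R$-linear categories $\cC$ and $\cC^\vee$ with the same objects. These are the finite formal sums of symbols $AP_\sigma A'$, with $A,A'\in\cH$ and $\sigma\in\Sigma$.

In $\cC$, let $P_\sigma$ be the projective pro-object of $\cP(X)$ that corepresents the exact functor $F\mapsto\Phi_\sigma(F|_{\bar T_+})$. (We suppress the shift that makes the restriction perverse.) It is the extension by zero of a projective pro-object of $\cP(X_+)\simeq\cP(\bar T_+)$. The symbol $AP_\sigma A'$ stands for $A*P_\sigma*A'$, and the morphisms are those of pro-objects. All these objects are projective, because $\cH$ acts by exact functors with exact adjoints.

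In $\cC^\vee$, let $P_\sigma$ be the complex $\IC_{\sigma,1}$ on $X^\vee$. The symbol $AP_\sigma A'$ again stands for the convolution, and the morphisms are $\Ext^\bullet_\bT\otimes_{S^W}R$.

The category $\cH$ acts on both sides of $\cC$ and of $\cC^\vee$. By Proposition \ref{toric}, the full subcategories on the objects $P_\sigma$ are identified: both have endomorphism algebra $\hat S\otimes_SE(Y_+)$. We call their morphisms {\it toric}.

\begin{proposition}\label{key}
Each of $\cC$ and $\cC^\vee$ has the following properties.
\begin{enumerate}[\rm(1)]
\item The functor $A\mapsto AP_0$ is fully faithful, and agrees with the toric identification $\End(P_0)=\hat S$. There are isomorphisms $c_A:AP_0\to P_0A$, natural in $A$ and compatible with tensor products.
\item All spaces of morphisms are torsion free over $R$.
\item For $s\in W_\sigma$ there is an isomorphism $\gamma:\Theta_sP_\sigma\to P_\sigma\Theta_s$ such that $\gamma\circ(\Theta_s\beta_j)=(\beta_j\Theta_s)\circ c_{\Theta_s}$ for all $j$.
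\item Every morphism is a sum of composites of morphisms $f\cdot g\cdot f'$, where $f$ and $f'$ are morphisms of $\cH$, and $g$ is either toric or one of the $\gamma^{\pm1}$.
\end{enumerate}
\end{proposition}

\noindent{\bf Step 3.1: proof of (1).} In $\cC$, the object $P_0$ corepresents the stalk at $1\in G$. So it is the extension by zero of $K$. Now (1) follows from the invertibility of $K$ and the definition of the right action. In $\cC^\vee$, the object $P_0$ is the unit of (E), placed on $G^\vee\times\{0\}$, and (1) is clear.

\vskip .2cm
\noindent{\bf Step 3.2: proof of (2).} In $\cC$, a nonzero element of $R$ acts by a monomorphism on $P_\tau|_{X_+}$, by Proposition \ref{toric}(i). Extension by zero along the affine inclusion $X_+\to X$ is exact, and so are the actions of $\cH$. Hence the element acts by a monomorphism on every $AP_\tau A'$. This proves (2).

In $\cC^\vee$, adjunction reduces us to the spaces $\Hom(AP_\sigma,P_\tau A')$ with $A$ and $A'$ indecomposable. Divide $X^\vee$ by the free right action of $B^\vee$, to get $G^\vee/B^\vee\times Y$. There $P_\tau A'=A'\boxtimes\IC(Y_\tau)$. The restriction of $AP_\sigma$ to $\{wB^\vee\}\times Y$ is $A_w\otimes\IC(wY_\sigma)$, where $A_w$ is the stalk of $A$ at $w$.

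Filter $G^\vee/B^\vee$ by Bruhat cells. If $A_w'^{\,!}$ is the costalk of $A'$ along the cell of $w$, this cell contributes
\[
\Hom_k(A_w,A_w'^{\,!})\otimes\Ext^\bullet_{T^\vee}(\IC(wY_\sigma),\IC(Y_\tau)).
\]
The variety $wY_\sigma$ is $\Spec\bC[w\sigma\cap N]$, and $wY_\sigma\cap Y_\tau=Y_{w\sigma\cap\tau}$. So Proposition \ref{toric}(i), for the fan formed by the faces of $w\sigma$ and of $\tau$, shows that each contribution is torsion free. All contributions have the same parity, so they are the quotients of a filtration of the total $Ext$ group. This proves (2).

\vskip .2cm
\noindent{\bf Step 3.3: proof of (3).} It suffices to find isomorphisms
\[
\gamma:\Theta_sP_\sigma\to P_\sigma\Theta_s,\qquad\gamma_0:\Theta_sP_0\to P_0\Theta_s
\]
that are intertwined by all the $\beta_j$. Indeed, by (1), $\gamma_0$ differs from $c_{\Theta_s}$ by an automorphism of $\Theta_s$, and we can correct $\gamma$ by the same automorphism.

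Consider $\cC^\vee$. The group $G_s$ acts on $Y_\sigma$ through $T^\vee_\sigma$. For a $T^\vee_\sigma$-equivariant complex $F$ on $Y_\sigma$, both $\Theta_s*F$ and $F*\Theta_s$ are therefore equal to $k_{G_s/B^\vee}[1]\boxtimes F$, naturally in $F$. Apply this to the morphisms $\beta_j$.

Consider $\cC$. Let $L_s$ be the common Levi subgroup of $G_s$ and of the opposite parabolic subgroup $G_s^-$. Let $\Omega=R_uG_s\cdot L_s\cdot R_uG_s^-$, an open subset of $G$. Since $s\in W_\sigma$, the group $L_s$ commutes with $T_\sigma$, and hence with all points of $\bar T_\sigma$. So the map
\[
\mu:\Omega\times\bar T_\sigma\to X,\qquad(u\,l\,u^-,z)\mapsto u\,l\,z\,u^-,
\]
is equivariant for $G_s$ on the left and $G_s^-$ on the right, both acting on the factor $\Omega$.

Let $F\in D(X)$ and $F'\in D(\bar T_\sigma)$. Since $K$ corepresents the stalk at $1$, we have, up to a fixed shift,
\[
\Hom(F',F|_{\bar T_\sigma})=\Hom(K\boxtimes F',\mu^*F).
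\]
The functor $\mu^*$ commutes with both actions of $\Theta_s$, and $\Theta_s$ is self-dual. Therefore
\begin{align*}
\Hom(F',(\Theta_s*F)|_{\bar T_\sigma})&=\Hom((\Theta_s*K)\boxtimes F',\mu^*F),\\
\Hom(F',(F*\Theta_s)|_{\bar T_\sigma})&=\Hom((K*\Theta_s)\boxtimes F',\mu^*F).
\end{align*}
As $\Theta_s*K\cong K*\Theta_s$, Yoneda's lemma gives an isomorphism $(\Theta_s*F)|_{\bar T_\sigma}\cong(F*\Theta_s)|_{\bar T_\sigma}$, natural in $F$. By Proposition \ref{toric}(iii), it induces isomorphisms
\[
\Phi_\sigma(\Theta_s*F)\cong\Phi_\sigma(F*\Theta_s),\qquad\Phi_0(\Theta_s*F)\cong\Phi_0(F*\Theta_s),
\]
which are intertwined by the $\beta_j$. Passing to the corepresenting objects gives $\gamma$ and $\gamma_0$.

\vskip .2cm
\noindent{\bf Step 3.4: proof of (4).} Call the morphisms described in (4) {\it elementary}. They are stable under both actions of $\cH$, and they include the units and counits of the adjunctions coming from $\cH$. So it suffices to show that every morphism from some $P_\sigma$ to $M=AP_\tau A'$ is elementary.

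For $\nu\in\Sigma$ define a functor $\pi_\nu$ to finite dimensional vector spaces by
\[
\pi_\nu(M)=\Hom(M,\nabla_{\nu,1})^*\ \text{ in }\cC,\qquad
\pi_\nu(M)=k\otimes_{S_\nu}M^!_{\nu,1}\ \text{ in }\cC^\vee.
\]
Call a morphism {\it $\nu$-surjective} if $\pi_\nu$ takes it to a surjection. Write $r_\nu=r_J$, where $J$ is the set of simple reflections in $W_\nu$. We make four claims.
\begin{enumerate}[\rm(a)]
\item Let $t$ run over generators of $\Hom(P_\nu,P_\tau)$. Then the sum of the maps $AtA':AP_\nu A'\to AP_\tau A'$ is $\nu$-surjective.
\item The maps $(r_\nu A)P_\nu A'\to AP_\nu A'$ and $AP_\nu(r_\nu A')\to AP_\nu A'$ are $\nu$-surjective.
\item The map $(r_\emptyset A)P_\nu\to AP_\nu$ is $\nu$-surjective.
\item Suppose given a $\nu$-surjective map $f_\nu:P_\nu^{m_\nu}\to M$ for every $\nu$. Then every morphism $P_\sigma\to M$ has the form $\sum_\nu f_\nu t_\nu$, with the $t_\nu$ toric.
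\end{enumerate}

These claims imply (4), as follows. By (a) and (b), a sum of copies of $(r_\nu A)P_\nu(r_\nu A')$ has an elementary $\nu$-surjective map to $M$. The object $r_\nu A'$ is a summand of a sum $A''$ of products of $\Theta_s$ with $s\in W_\nu$. The maps $\gamma$ give an elementary isomorphism
\[
(r_\nu A)A''P_\nu\cong(r_\nu A)P_\nu A''.
\]
Now apply (c), noting that the objects of $\cH_\emptyset$ are sums of copies of the unit. We obtain an elementary $\nu$-surjective map $P_\nu^{m_\nu}\to M$, and (d) finishes the argument.

\vskip .1cm
{\it Proof of} (a). In $\cC^\vee$, the space $\pi_\nu(M)$ depends only on the $!$-restriction of $M$ to $O^\vee_\nu$, and this restriction commutes with convolution. The restriction of $P_\tau$ is a sum of shifted copies of that of $P_\nu$. By Lemma \ref{parity}, the inclusions of the summands extend to maps $P_\nu\to P_\tau$. This gives (a).

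In $\cC$, put $F=A^**\nabla_{\nu,1}*A'^*$. By adjunction, we must show that for every nonzero $f:P_\tau\to F$ some composite $ft$ is nonzero. By \eqref{wall}, $F|_{X_+}$ is an iterated extension of copies of $\nabla_{\nu,1}|_{X_+}$. So the image of $f|_{X_+}$ contains $\IC_{\nu,1}|_{X_+}$, and it receives a nonzero map from $P_\nu|_{X_+}$. By projectivity this map lifts to $P_\tau|_{X_+}$, which gives (a).

\vskip .1cm
{\it Proof of} (b) {\it and} (c). By symmetry we treat only the left action. For (b), let $J$ be as above, and let $I'\subset W\times_{W_\nu}W$ consist of the classes of the pairs $(1,y)$. For (c), let $J=\emptyset$ and $I'=\{1\}$, and let $A'$ be the unit.

Let $\cD$ be the triangulated category generated by the $\nabla_{\nu,a}$, $a\in I'$. By \eqref{wall}, it contains $\nabla_{\nu,1}*A'$ and $\nabla_{\nu,1}*A'^*$, and it is stable under left convolution with $\Delta_s$ and $\nabla_s$ for $s\in J$. If $u$ is minimal in $uW_J$, then $|ua|=l(u)+|a|$ for all $a\in I'$. So \eqref{conv} gives
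\[
\Delta_u*\nabla_{\nu,a}=\nabla_{\nu,ua}\ \text{ on }X,\qquad
\nabla_u*\nabla_{\nu,a}=\nabla_{\nu,ua}\ \text{ on }X^\vee.
\]
Let $w\notin W_J$, and write $w=uw'$ with $w'\in W_J$. We see that $\Delta_w*\cD$ on $X$, and $\nabla_w*\cD$ on $X^\vee$, lie in the category generated by the $\nabla_{\nu,b}$ with $b\ne1$.

On $X$, these $\nabla_{\nu,b}$ vanish on $X_+$. By Lemma \ref{restr}(ii), the map
\[
A^**\nabla_{\nu,1}*A'^*\to(r_JA)^**\nabla_{\nu,1}*A'^*
\]
is therefore an isomorphism on $X_+$. Applying $\Hom(P_\nu,-)$ gives the claim.

On $X^\vee$, these $\nabla_{\nu,b}$ have zero costalk along $X^\vee_{\nu,1}$. The objects $P_\nu$ and $\nabla_{\nu,1}$ have the same $!$-restriction to $O^\vee_\nu$. So the claim follows from Lemma \ref{restr}(i).

\vskip .1cm
{\it Proof of} (d). In $\cC$, the map $\bigoplus_\nu f_\nu$ is surjective on $X_+$. Otherwise its cokernel there would have a simple quotient, which imbeds in some $\nabla_{\nu,1}|_{X_+}$. By adjunction we would get a nonzero map $M\to\nabla_{\nu,1}$ that kills $f_\nu$, a contradiction. Since $P_\sigma$ is the extension by zero of a projective object on $X_+$, every map $P_\sigma\to M$ lifts through $\bigoplus_\nu f_\nu$.

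In $\cC^\vee$, Lemma \ref{parity} filters $\Hom(P_\sigma,M)$ by the completions of the modules $\Hom_{S_\nu}(\cL_{\sigma,\nu},M^!_{\nu,1})$. The composites $f_\nu t_\nu$ lie in the step of this filtration indexed by $(\nu,1)$. They surject onto the corresponding quotient, by Nakayama's lemma and the last part of Lemma \ref{parity}. This completes the proof of Proposition \ref{key}.\qed

\vskip .2cm
\noindent{\bf Step 3.5: comparison of $\cC$ and $\cC^\vee$.} Let $\mathbb F$ be the fraction field of $R$. In either category, the map
\[
(AA'P_0)^m\xrightarrow{\ c_{A'}\ }(AP_0A')^m\xrightarrow{\ (\beta_j)\ }AP_\sigma A'
\]
becomes invertible over $\mathbb F$, by Proposition \ref{toric}(i). Conjugation by these maps, together with (1), defines a functor $V$ to $\cH\otimes_R\mathbb F$ with $V(AP_\sigma A')=(AA')^m$. It is faithful by (2).

By (1), we have $V(f\cdot g\cdot f')=f\otimes V(g)\otimes f'$. If $g$ is toric, then $V(g)$ is the matrix of $g$ in the bases $(\beta_j)$, which is the same for both categories. By (3), $V(\gamma)$ is the identity. So (4) shows that the two functors $V$ have the same image on every space of morphisms. We obtain an isomorphism of categories
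\[
\cC\cong\cC^\vee.
\]
It is the identity on objects and commutes with both actions of $\cH$. In particular it is $S\otimes S$-linear.

For $i=(\sigma,a)$ put $M_i=A_iP_\sigma A_i'$. On $X$, the space $\Hom(M_i,\nabla_{\tau,b})$ vanishes unless $\tau\le\sigma$. For $\tau=\sigma$, \eqref{wall} shows that its dimension is the number of pairs of subwords of the two chosen reduced expressions that represent $b$. So $\Hom(M_i,\nabla_j)$ is zero for $j>i$, and is one dimensional for $j=i$.

The composition factors of $\nabla_j/\IC_j$ have labels larger than $j$. So the same statement holds with $\IC_j$ in place of $\nabla_j$. Thus $M_i$ is the sum of the projective cover $\Pi_i$ of $\IC_i$ and of copies of $\Pi_h$ with $h<i$. By Proposition \ref{good}(iii) and induction on $i$, the induced equivalence of idempotent completions takes $\Pi_i$ to $\IC_i$. Therefore
\begin{equation}\label{end}
\End\Big(\bigoplus_i\Pi_i\Big)\cong\hat S\otimes_SE(X^\vee).
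\end{equation}

The functor $\Hom(\bigoplus\Pi_i,-)$ is fully faithful on $\cP(X)$. The algebra \eqref{end} is finite over $\hat S$. Its finite dimensional modules are thus finitely presented, and so lie in the image of this functor. They are exactly the nilpotent $E(X^\vee)$-modules. This proves Theorem \ref{main}(i), with an $S\otimes S$-linear equivalence.\qed

\section{\bf Proof of Theorems \ref{main}(ii) and \ref{koszul}: Step 4}

We write $\Hom^p$ for morphisms of degree $p$ in the derived category of sheaves. We extend it to ind-objects in the second variable by taking colimits. Recall from \cite[3.1.16]{BBD} that the realization functor from the derived category of a heart is fully faithful if and only if every class in $\Hom^p(F,F')$, $p>0$, is killed by some monomorphism out of $F'$.

\begin{lemma}\label{inj}
Let $Z$ have a good stratification, and let $\mathcal I$ be an injective ind-object of $\cP(Z)$. Then $\Hom^p(F,\mathcal I)=0$ for all $F\in\cP(Z)$ and $p>0$. Consequently $D^b(\cP(Z))\simeq D(Z)$.
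\end{lemma}

\begin{proof}
The case $p=1$ is clear. A single stratum has the homotopy type of a torus, and in that case the claim follows from the Artin--Rees lemma.

In general we use induction on the number of strata. Let $j$ be the inclusion of an open stratum, and let $i$ be that of its complement. The functors $j^*$ and ${}^pH^0i^!$ have exact left adjoints. So $j^*\mathcal I$ and $\mathcal I'={}^pH^0i^!\mathcal I$ are injective. For $F$ perverse on the complement there is an exact sequence
\[
\Hom^1(i_*F,\mathcal I)\to\Hom(F,{}^pH^1i^!\mathcal I)\to\Hom^2(F,\mathcal I').
\]
Its outer terms vanish, so ${}^pH^1i^!\mathcal I=0$. Hence the sequence
\[
0\to i_*\mathcal I'\to\mathcal I\to j_*j^*\mathcal I\to0
\]
is exact. Now let $F\in\cP(Z)$ be arbitrary. Then $\Hom^p(F,j_*j^*\mathcal I)=0$ for $p\ge1$. Also $\Hom^p(F,i_*\mathcal I')=0$ for $p\ge2$, because $i^*F$ lies in perverse degrees $-1$ and $0$. The lemma follows.
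\end{proof}

Let $\tilde Z=Z\times\bA^n$, stratified by the products of the strata of $Z$ with the $\Gm^n$-orbits. Let $\cP_\bT(\tilde Z)\subset\cP(\tilde Z)$ consist of the objects that are equivariant for the diagonal action of $\bT$. These are the objects on which the monodromy action of $\pi_1(\bT)$ is trivial.

Put $E_n=E(\bA^n)$, an algebra familiar from hypertoric category $\mathcal O$ \cite{BLPW}. It is free over $H^\bullet_\bT(pt)$, since the $Ext$ group between two coordinate subspaces is free of rank one. By the K\"unneth formula,
\begin{equation}\label{kunneth}
\tilde E(Z)=E(Z)\otimes_{H^\bullet_\bT(pt)}E_n.
\end{equation}

\begin{lemma}\label{stab}
The realization functor from $D^b(\cP_\bT(\tilde Z))$ to the $\bT$-equivariant derived category of $\tilde Z$ is fully faithful. In particular, $\tilde E(Z)$ is the Yoneda algebra of $\cP_\bT(\tilde Z)$.
\end{lemma}

\begin{proof}
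Let $\mathcal J=\mathcal I\boxtimes\mathcal I'$, where $\mathcal I$ and $\mathcal I'$ are the injective hulls of simple objects on $Z$ and on $\bA^n$. By Lemma \ref{inj} and the K\"unneth formula, $\Hom^p(F,\mathcal J)=0$ for $p>0$ and simple $F$, hence for all $F\in\cP(\tilde Z)$. So $\mathcal J$ is injective, and every object of $\cP(\tilde Z)$ imbeds in a finite sum of such $\mathcal J$.

By Proposition \ref{toric}, $\mathcal I'$ corresponds to a summand of the graded dual of $E_n$. As $E_n$ is free, the group cohomology $H^q(\pi_1(\bT),\mathcal I')$ vanishes for $q>0$. The object $\mathcal I$ is a union of iterated extensions of objects with trivial monodromy. Hence $H^q(\pi_1(\bT),\mathcal J)=0$ for $q>0$ as well.

The forgetful functor from the equivariant derived category has a right adjoint, the averaging functor. On an object $F'\in\cP(\tilde Z)$, its $q$-th perverse cohomology is $H^q(\pi_1(\bT),F')$. For equivariant $F$ and $p>0$ we conclude that
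\[
\Hom^p_\bT(F,\mathcal J^{\pi_1(\bT)})=\Hom^p(F,\mathcal J)=0.
\]
Every object of $\cP_\bT(\tilde Z)$ imbeds in a sum of objects $\mathcal J^{\pi_1(\bT)}$. The lemma follows.
\end{proof}

The next argument, which extracts a grading from weights, is modelled on \cite[\S4]{BGS}.

\begin{lemma}\label{weights}
There is a Koszul algebra $\Lambda$, with finite dimensional graded pieces, such that $\cP_\bT(\tilde X^\vee)\simeq\nil\Lambda$.
\end{lemma}

\begin{proof}
The variety $\tilde X^\vee$, its strata and the group actions are all defined over $\mathbb Q$. By the comparison theorem, we may regard $\cP_\bT(\tilde X^\vee)$ as a category of $\ell$-adic sheaves over $\bar{\mathbb Q}$. Choose $\varphi\in\mathrm{Gal}(\bar{\mathbb Q}/\mathbb Q)$ whose eigenvalue $q$ on $H^2(\mathbb P^1)$ has infinite order, and fix $q^{1/2}$. Then $\varphi$ acts on our category and fixes its simple objects.

Say that a $\varphi$-equivariant complex has property $(*)$ if its stalks in degree $m$ have the single eigenvalue $q^{m/2}$, for all $m$. Normalize $\IC_i$ so that $(*)$ holds along the $i$-th stratum. We claim that $(*)$ then holds everywhere, and we follow the proof of Proposition \ref{good}(iii).
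\begin{itemize}
\item For $\IC_{\sigma,1}$, the stalks come from products of divisor classes.
\item Convolution with $k_{G_s}$ preserves $(*)$, since a point contributes $k$ and an affine line contributes $k(-1)[-2]$.
\item The sheaf $\IC_i$ is a geometric summand of multiplicity one in $A_i*\IC_{\sigma,1}*A_i'$. So its stalks are $\varphi$-stable subquotients of the stalks of that complex.
\end{itemize}
This proves the claim, and by duality the costalks have the same property. By Lemma \ref{parity} and \eqref{kunneth}, $\varphi$ has the single eigenvalue $q^{m/2}$ on the part of degree $m$ of $\tilde E(X^\vee)$.

Write $\cP_\bT(\tilde X^\vee)$ as the category of finite dimensional discrete modules over a complete basic algebra $\hat\Lambda$, with radical $\mathfrak r$. The action of $\varphi$ lifts to an automorphism of $\hat\Lambda$ that fixes the primitive idempotents. The space $\mathfrak r/\mathfrak r^2$ is dual to $\Ext^1$. So $\varphi$ has the single eigenvalue $q^{-m/2}$ on $\mathfrak r^m/\mathfrak r^{m+1}$.

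The generalized eigenspaces of $\varphi$ now exhibit $\hat\Lambda$ as the completion of a positively graded algebra $\Lambda$ with semisimple $\Lambda_0$. By Lemma \ref{stab}, the group $\Ext^m_\Lambda(\Lambda_0,\Lambda_0)$ is the part of degree $m$ of $\tilde E(X^\vee)$. It has eigenvalue $q^{m/2}$, so it lies in internal degree $m$. Thus $\Lambda$ is Koszul.
\end{proof}

\noindent{\bf Proof of Theorem \ref{koszul}.} By Lemmas \ref{stab} and \ref{weights}, $\tilde E(X^\vee)$ is the Yoneda algebra of $\Lambda$. By \cite[Theorem 1.2.5]{BGS}, it is therefore Koszul, and its own Yoneda algebra is $\Lambda$.

On the other hand, $\tilde X$ is a toroidal imbedding of $G\times\Gm^n$. Its dual is $X^\vee\times(\Gm^n\times\bA^n)$, whose $Ext$ algebra is $E(X^\vee)\otimes E_n$. Theorem \ref{main}(i) gives
\[
\cP(\tilde X)\simeq\nil\big(E(X^\vee)\otimes E_n\big).
\]
Under this equivalence, $\IC_i\boxtimes\IC(\bA^J)$ receives the label $(i,J^c)$, where $J^c$ is the complement of $J$.

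The logarithms of the diagonal monodromy act by the elements $z\otimes1+1\otimes z$, with $z\in N\oplus N\cong\mathbb Z^n$. Let $T^\vee\times T^\vee$ act on $\bA^n$ through the inverse of the dual of the isomorphism $T\times T\cong\Gm^n$; this is the matching choice in the theorem. By \eqref{kunneth}, the quotient of $E(X^\vee)\otimes E_n$ by these elements is $\tilde E(X^\vee)$. Hence
\begin{equation}\label{tilde}
\cP_\bT(\tilde X)\simeq\nil\tilde E(X^\vee).
\end{equation}
Lemma \ref{stab} for $X$ now shows that the Yoneda algebra of $\tilde E(X^\vee)$ is $\tilde E(X)$. So $\tilde E(X)\cong\Lambda$, and the theorem follows.\qed

\vskip .2cm
\noindent{\bf Proof of Theorem \ref{main}(ii).} We have just shown that $\cP_\bT(\tilde X^\vee)\simeq\nil\tilde E(X)$, where $\IC_i\boxtimes\IC(\bA^J)$ has the label $(i,J^c)$.

Equivariant sheaves on the open subset $X^\vee\times\Gm^n$ are the same as sheaves on $X^\vee$. So restriction gives an exact functor $\cP_\bT(\tilde X^\vee)\to\cP(X^\vee)$. Extension by zero is a fully faithful left adjoint to it. Hence $\cP(X^\vee)$ is the Serre quotient of $\cP_\bT(\tilde X^\vee)$ by the simple objects with $J^c\neq\emptyset$.

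This quotient is $\nil e\tilde E(X)e$, where $e$ is the sum of the idempotents with labels $(i,\emptyset)$. These labels belong to the sheaves supported on $X\times\{0\}$, so $e\tilde E(X)e=E(X)$. This proves (ii). The last assertion of Theorem \ref{main} is Lemma \ref{inj}.\qed

\section{\bf Conclusions: Proof of Corollary \ref{cor}}

(i) The sheaf $\Delta_i$ is the largest quotient of $\Pi_i$ whose composition factors, apart from its top, have labels larger than $i$. In other words, it is the quotient of $\Pi_i$ by the images of all non-invertible maps $\Pi_h\to\Pi_i$ with $h\le i$.

We compute $[\Delta_i:\IC_j]=\dim\Hom(\Pi_j,\Delta_i)$ on $X^\vee$, using \eqref{end}. By Lemma \ref{parity}, the quotient of $\Ext^\bullet_\bT(\IC_j,\IC_i)$ by the maps that factor through the $\IC_h$, $h<i$, is $\Hom_{S_i}((\IC_j)_i,S_i)$. Dividing further by the endomorphisms of $\IC_i$ of positive degree leaves the dual of the ordinary stalk of $\IC_j$.

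(ii) The category $D^b_{B\times B^-}(X)$ is generated by the $\IC_i$. By Lemma \ref{stab} and \eqref{tilde}, it is the subcategory of $D^b(\nil\tilde E(X^\vee))$ generated by the simple modules that correspond to sheaves on $X\times\{0\}$.

Compute the derived endomorphism algebra of these modules from their graded minimal resolutions. It carries an internal grading. Since $\tilde E(X^\vee)$ is Koszul, the internal and cohomological degrees agree on its cohomology. Truncating in each internal degree shows that this dg-algebra is formal. Its cohomology is $E(X)$, and (ii) follows by derived Morita theory.

(iii) The simple $G\times G$-equivariant perverse sheaves on $X$ are the $\IC_{\sigma,1}$. Passing from a connected reductive group to its maximal torus extends scalars in equivariant $Ext$ groups. So $\mathcal B'=e'E(X)e'$, where $e'$ is the sum of the idempotents with labels $(\sigma,1)$. Now apply Theorem \ref{main}(ii).\qed

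\end{document}
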